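# A converse to Bott's vanishing theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a transversely oriented plane field of codimension three, on a closed manifold of any dimension, is homotopic to a smooth foliation if and only if the rational Pontryagin class of its normal bundle has square zero. In any codimension $q$ it is enough that the rational characteristic ring of the normal bundle vanish, at the level of forms, above degree $12q/7$. The same conditions make a fiber bundle cobordant to a flat bundle. The proof combines a homology decomposition of $BSO(q)$ with explicit Haefliger structures built from twist maps.

## 1. Introduction

Let $M$ be a closed smooth manifold and let $\xi\subset TM$ be a plane field of codimension $q\ge2$, with oriented normal bundle $\nu=TM/\xi$. If $\xi$ is homotopic to a smooth foliation, then by Bott's theorem [B] the rational Pontryagin ring of $\nu$ vanishes above degree $2q$.

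Our aim is to prove a converse with no restriction on the dimension of $M$. In codimension three the answer is complete: *$\xi$ is homotopic to a foliation if and only if $p_1(\nu)^2=0$ in $H^8(M;\mathbb Q)$.* In every codimension, *$\xi$ is homotopic to a foliation whenever the rational Pontryagin and Euler classes of $\nu$ vanish*, whatever the torsion invariants of $\nu$ may be.

Both statements are cases of our main theorem. It asks only that the rational characteristic ring of $\nu$ vanish, at the level of forms, above a degree $n(q)>12q/7$. For $q=3,5,7,9,11$ this matches Bott's range. In these codimensions Bott's condition is therefore sufficient on every formal manifold, for instance on a Kähler manifold. In the remaining codimensions we do not reach Bott's range.

The question arises in the index theory of foliated bundles. The higher index theorem of [N] pairs the index of a leafwise elliptic operator with classes from the classifying space of the foliation, among them the characteristic classes of the normal bundle. One wants to know which normal bundles occur. Our theorem shows that, under the same conditions on its vertical tangent bundle, a fiber bundle over a base of any dimension is cobordant to a flat one.

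Thurston [T1, T2] showed that $\xi$ is homotopic to a foliation if $\nu$ is trivial or if $\dim M\le q+2$. Haefliger and Thurston conjectured that $\dim M\le2q+1$ is enough. See [Na2] for an account, and [Me2] for an announcement of the case $\dim M\le 2q$, which we do not use. That conjecture concerns manifolds of bounded dimension. In class $C^1$ there is no obstruction at all [Ts].

The closest antecedents of our work concern torsion. Bott and Heitsch [BH] showed that the vanishing theorem fails integrally. Milnor [Mi] showed that flat bundles carry all the mod $p$ homology of the classifying space of a Lie group. Nariman [Na1] used a section of the normal bundle map after $p$-completion in codimension two.

The proof has two parts. We first construct a Haefliger structure on the torsion part of $BSO(q)$, using the decomposition of Jackowski, McClure and Oliver [JMO]. We then extend it over the rational cells of dimension less than $n(q)$.

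For an example, let $M$ be an odd dimensional sphere or a lens space. It has no rational cohomology in positive even degrees, so every $\xi$ as above is homotopic to a foliation. This cannot be seen from flat normal bundles alone, since over a simply connected manifold those are trivial.

## 2. Statement of the problem

All foliations are $C^\infty$. We replace spaces by CW complexes and maps by inclusions when convenient, and write $X/\!/G$ for a homotopy quotient.

Let $\Gamma_q$ be the groupoid of germs of diffeomorphisms of $\mathbb R^q$. A *structure* on a vector bundle $\nu$ of rank $q$ is a Haefliger structure [H] whose normal bundle is identified with $\nu$. Up to homotopy it is a lift of the classifying map through $B\Gamma_q\to BO(q)$. We denote the homotopy fiber of this map by $F_q$.

Structures can be pulled back, added, and glued along subcomplexes, and they have the homotopy extension property. Adding the trivial structure on $\mathbb R^k$ is called *stabilization*. If a discrete group acts on a manifold, the tangent bundle induces a bundle with a structure on the homotopy quotient. In particular a flat vector bundle has a structure.

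By property (1) below, the problem of the introduction reduces to the following one.

**(NOR)** *Determine the vector bundles over a finite complex that have a structure.*

Let $R=H^*(BSO(q);\mathbb Q)$. This is a polynomial algebra, so an oriented bundle $\nu$ over $X$ defines a morphism from $R$ to the algebra $A_{PL}(X)$ of rational forms [Su], unique up to homotopy. We say that $\nu$ has *height at most $n$* if this morphism factors through $R/R^{>n}$ in the homotopy category of commutative differential algebras. The condition depends only on the rational Pontryagin and Euler classes of $\nu$.

If $\nu$ has height at most $n$, then its characteristic ring vanishes above degree $n$. The converse holds if $X$ is formal. It also holds if $q=2$ or $3$, because $R^{>n}$ is then a principal ideal. A bundle whose rational characteristic classes vanish has height zero.

For $q$ odd, a Bott connection shows that the normal bundle of a foliation satisfies the real analogue of the condition with $n=2q+1$. This includes the vanishing of Shulman's Massey products [Sh].

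We now list the results that will be used.

**(1)** A plane field of codimension $q\ge2$ on a closed manifold is homotopic to a foliation if and only if its normal bundle has a structure [T1].

**(2)** The space $F_q$ is $(q+1)$-connected [T2].

**(3)** (Mather–Thurston) A smooth bundle with closed fiber over a closed oriented manifold is cobordant to a flat bundle if its vertical tangent bundle has a structure. See [Me1, §1.2].

**(4)** Let $G$ be a compact Lie group and $p$ a prime. There is a finite category of orbits $G/P$ for which $\operatorname{hocolim}EG\times_GG/P\to BG$ is a mod $p$ homology equivalence [JMO]. Each $P$ is an extension of a finite $p$-group by a torus, and one of them contains a given maximal torus. If $P^\delta$ denotes $P$ made discrete, then $BP^\delta\to BP$ is a mod $p$ homology equivalence [Mi].

**(5)** For a pointed nilpotent space $X$ let $\tau X$ be the homotopy fiber of $X\to X_{\mathbb Q}$. The natural map $\tau X\to\tau(\prod_pX_p^\wedge)$ is an equivalence [DDK]. A mod $p$ homology equivalence of arbitrary spaces induces an equivalence of $p$-completions [BK].

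**(6)** Let $(Y,Y_0)$ be a pair carrying a bundle of rank $q$, with orthogonal frame bundle $(\bar Y,\bar Y_0)$. For a spectrum $\mathcal M$ with an action of $O(q)$ put
$$H_*(Y,Y_0;\mathcal M)=\pi_*\big((\bar Y/\bar Y_0\wedge\mathcal M)_{hO(q)}\big).$$
These groups are computed by an Atiyah–Hirzebruch spectral sequence with local coefficients $\pi_*\mathcal M$. We call the pair *rational* if the relative integral homology of its orientation double cover is a $\mathbb Q$-vector space. In that case
$$H_*(Y,Y_0;\mathcal M)=H_*(Y,Y_0;\mathcal M_{\mathbb Q}).$$
A smooth bundle whose fiber is closed and has nonzero Euler characteristic induces a surjection on $H_*(\,\cdot\,;\mathcal M_{\mathbb Q})$, by the transfer [BG].

**(7)** Regard $F_q$ as the frame bundle of $B\Gamma_q$, and put $\mathcal C=\Sigma^\infty(\operatorname{Cone}F_q/F_q)$. By (2), $\pi_i\mathcal C=0$ for $i<q+3$. A structure over $Y_0$ is an equivariant map $\bar Y_0\to F_q$, so it defines an equivariant map
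$$o:\Sigma^\infty\bar Y/\bar Y_0\to\mathcal C .$$
If the structure extends over $Y$, then $o$ is null. The converse holds if $(Y,Y_0)$ has relative dimension at most $2q+1$. This is the fiberwise Freudenthal theorem; see [KW].

The map $o$ induces homomorphisms
$$\partial:H_n(Y,Y_0;\mathcal M)\to\pi_n\big((\mathcal C\wedge\mathcal M)_{hO(q)}\big).$$
They are natural for maps of pairs that respect the bundles and, up to homotopy, the structures. Homology has compact supports, so $\partial=0$ if the structure extends over $Y_0\cup C$ for every finite subcomplex $C\subset Y$.

Call $\mathcal M$ *admissible* if the groups $\pi_i\mathcal M$ are finitely generated and vanish unless $0\le i\le q-2$.

**Lemma 1.** *Let $Y$ be obtained from $Y_0$ by attaching finitely many cells of dimension at most $n\le2q+1$. A structure over $Y_0$ extends over $Y$ if $\partial$ vanishes on $H_n(Y,Y_0;\mathcal M)$ for all admissible $\mathcal M$.*

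*Proof.* The spectrum $Q=\Sigma^\infty\bar Y/\bar Y_0$ is a module over $\Sigma^\infty O(q)_+$ with finitely many free cells, of dimension at most $n$. Let $\mathcal M$ be the $n$-fold suspension of the dual module. It is connective and has finitely generated homotopy groups.

Naturally in $\mathcal N$, the group $\pi_n((\mathcal N\wedge\mathcal M)_{hO(q)})$ consists of the equivariant homotopy classes $Q\to\mathcal N$. So the identity of $Q$ is a class in $H_n(Y,Y_0;\mathcal M)$, and $\partial$ sends it to $o$. Killing the homotopy groups of $\mathcal M$ above degree $q-2$ does not change the target of $\partial$, since $(q-1)+(q+3)>n$. Hence $o=0$, and (7) applies. ∎

**Converse Problem.** *Does every oriented bundle of rank $q$ and height at most $2q+1$ over a finite complex have a structure?*

We shall answer this affirmatively with $2q+1$ replaced by
$$n(q)=\min(2q+1,\ 4J+3),\qquad J=\lfloor(3q+2)/7\rfloor .$$
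Here $J$ is the largest integer with $2J+\lfloor J/3\rfloor\le q$. We always have $n(q)>12q/7$, and $n(q)=2q+1$ for $q=2,3,4,5,7,9,11$.

## 3. Torsion bundles and plane bundles

Put $m=\lfloor q/2\rfloor$. Let $T=SO(2)^m$ be the maximal torus of $SO(q)$ and $T_0=(\mathbb Q/\mathbb Z)^m$ its torsion subgroup.

**Lemma 2.** *For $q\ge3$ the universal bundle over $Z=\tau BSO(q)$ has a structure whose pullback to $BT_0$ is the flat structure.*

*Proof.* Let $G=SO(q)$. In the diagram of (4) replace $G$ and the orbits by the underlying discrete sets, and let $Z_p$ be the resulting homotopy colimit. Let $E$ be the orientation cover of $B\Gamma_q$, which is simply connected. We have maps
$$BT_0\to Z_p\to BG^\delta\to E\to BG ,$$
and $Z_p\to BG$ is a mod $p$ homology equivalence by (4). Thus $(Z_p)^\wedge_p\to BG^\wedge_p$ is an equivalence.

Omit $BG^\delta$ from the sequence, complete at $p$, take the product over all $p$, and apply $\tau$. By (5) we obtain
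$$\tau BT_0\to\tau\Big(\prod_p(Z_p)_p^\wedge\Big)\to\tau E\to\tau BG ,$$
where the composite of the last two maps is an equivalence. Since $BT_0$ is rationally acyclic, $\tau BT_0=BT_0$. Composing with $\tau E\to E$ gives the required structure. ∎

We next construct structures on stabilized plane bundles. The device is to cut off a flow so that it becomes trivial. It goes back to Reeb, and related constructions appear in [T1] and in Morita's work on flat circle bundles [Mo].

**Lemma 3.** *There are spaces $P_1\subset P_2\subset\cdots$ with a plane bundle $L$, and structures on $L\oplus\mathbb R^{k-1}$ over $P_k$, each extending the stabilization of the preceding one. The frame bundle $\bar P_k$ of $L$ is the rationalization of $S^{2k+1}$. The space $P_1$ contains $B(\mathbb Q/\mathbb Z)$ with its flat structure.*

*Proof.* Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $D$ be a $\mathbb Q$-vector space with an element $1$ and a linear map $D\to C^\infty(\mathbb R^a)$ preserving $1$.

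The group $G_0=(D/\mathbb Z)\rtimes\mathbb Z/2$ acts on $\mathbb R^a\times\mathbb C$ by $(y,z)\mapsto(y,e^{2\pi if(y)}z)$ and by complex conjugation. The group $G_1=D\rtimes\mathbb Z/2$ acts on $\mathbb R^{a+2}$ by
$$(y,s,\theta)\mapsto(y,s,\theta+\chi(s)f(y))$$
and by $\theta\mapsto-\theta$. Where $s>2$ it acts through $G_2=\mathbb Z/2$. Let $P(D)$ be the homotopy colimit of
$$(\mathbb R^a\times\mathbb C)/\!/G_0\leftarrow\{s<1\}/\!/G_1\to\mathbb R^{a+2}/\!/G_1\leftarrow\{s>2\}/\!/G_1\to\{s>2\}/\!/G_2 ,$$
where the first arrow is $z=e^{s+2\pi i\theta}$. All arrows come from equivariant local diffeomorphisms. So $P(D)$ has a structure on $L\oplus\mathbb R^a$, where $L$ is tangent to the level sets of $y$.

Up to homotopy $P(D)$ is the double mapping cylinder of $BG_0\leftarrow BG_1\to BG_2$, and $BG_1$ is the circle bundle of $L$ over $BG_0$. The frame bundles over these three spaces are $BD$, $BD\times S^1$ and $S^1$. On fundamental groups the two maps are $(f,l)\mapsto f\pm l$ and $(f,l)\mapsto l$. Hence the frame bundle of $P(D)$ is the join $BD*S^1$.

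Now let $a=k-1$. For $i\ge1$ choose a smooth function $\beta_i(y_i)$ equal to $0$ for $y_i\le2^{-i-2}$ and to $1$ for $y_i\ge2^{-i-1}$. Put $\beta_0=1$ and
$$\phi_i=\beta_i\prod_{i<l\le a}(1-\beta_l),\qquad 0\le i\le a .$$
Then $\sum\phi_i=1$. For $i\ge1$ the function $\phi_i$ vanishes near $\{y_i\le0\}$, and $\phi_0$ vanishes near $\{\sum y_i\ge1\}$.

Take $D=\mathbb Q^k$, with the basis vectors mapped to the $\phi_i$ and with $1$ their sum. Restrict $P(D)$ to the simplex $\Delta^a=\{y_i\ge0,\ \sum y_i\le1\}$. Over each face, replace $D$ by its quotient by the basis vectors of the vertices outside that face. These vectors act trivially near the face, so the structure descends. The resulting space is $P_k$. It is the part of $P_{k+1}$ over the face $y_k=0$, and its frame bundle is $(B\mathbb Q)^{*k}*S^1$. ∎

The union $P_\infty$ is therefore a model for $BO(2)$. Each $P_k$ has fundamental group $\mathbb Z/2$, and the map $P_k\to BO(2)$ has mod $p$ acyclic fiber for all $p$. The double cover of $P_k$ has finite dimensional rational cohomology by construction. By the Gysin sequence this cohomology is $\mathbb Q[x]/(x^{k+1})$, where $x$ is the Euler class. Consequently:

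- The relative integral homology of the double cover of $(P_{k+1},P_k)$ is $\mathbb Q$, in degree $2k+2$. The deck transformation acts on it by $(-1)^{k+1}$.
- The space $H_*(P_{2j};\mathbb Q)$ has a basis $1,b_1,\dots,b_j$, with $b_i$ of degree $4i$.

Lemma 3 realizes $b_j$ in codimension $2j+1$. We shall lower this by one for $j=1,2$. The next lemma uses configurations on the projective line, as in [PS].

**Lemma 4.** *Let $\mathcal O$ be the ring of germs of smooth functions at $0\in\mathbb R^3$. Conjugation by $\iota=\operatorname{diag}(1,-1)$ acts trivially on $H_3(SL_2(\mathcal O);\mathbb Q)$.*

*Proof.* Positive units of $\mathcal O$ are squares. So the $(-1)$-eigenspace is $H_3(PGL_2(\mathcal O);\mathbb Q^-)$, where the group acts on $\mathbb Q^-$ by the sign of the determinant.

Consider the complex whose simplices are the finite sets of points of $\mathbb P^1(\mathcal O)$ with distinct values at $0$. It is contractible, since every finite subcomplex lies in a cone. We use its equivariant homology spectral sequence.

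The stabilizer of a vertex is $\mathcal O\rtimes\mathcal O^*$. On $H_j(\mathcal O;\mathbb Q^-)$ the unit $2$ acts by $2^j$, and for $j=0$ the unit $-1$ acts by $-1$. Both are central in $\mathcal O^*$, so vertices contribute nothing. The stabilizer of an edge has a central element of negative determinant which fixes both vertices, so edges contribute nothing. The other stabilizers are finite.

In total degree $3$ only tetrahedra remain. Let $x_1,x_2,x_3,x_4$ be in cyclic order. By the invariance of the cross-ratio, the permutation $(14)(23)$ is induced by an element of $PGL_2(\mathcal O)$. This element reverses the cyclic order, so it has negative determinant. The permutation is even, so the tetrahedron contributes zero. ∎

**Lemma 5.** *The map $\bar P_3\to F_4$ defined by Lemma 3 is zero on $\pi_7$.*

*Proof.* Let $\Omega\subset\mathbb R^3$ be a ball around $0$. Let $H=C^\infty(\Omega,\widetilde{SL}_2(\mathbb R))$ and $H'=C^\infty(\Omega,SL_2(\mathbb R))$. Their homology and classifying spaces are those of discrete groups. Let $\zeta$ generate the kernel $\mathbb Z$ of $H\to H'$.

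The three maps sending $x\in\Omega$ to the rotation by $2\pi x_i$ generate a subgroup $\mathbb Z^3\subset H$. Its fundamental class $u\in H_3(H)$ satisfies $\iota u=-u$. By Lemma 4 we can shrink $\Omega$ so that $u$ vanishes in $H_3(H';\mathbb Q)$.

By the Gysin sequence, $u$ then comes rationally from a class in $H_2(H';\mathbb Q)$. Since $\iota$ inverts $\zeta$, this class can be taken $\iota$-invariant. The Euler class of the extension is anti-invariant, so it vanishes on this class, which therefore lifts to $H$. It follows that
$$Nu=\zeta\times\kappa\quad\text{in }H_3(H;\mathbb Z) \tag{3.1}$$
for some $\kappa\in H_2(H;\mathbb Z)$ and some integer $N>0$.

We now let $H$ act on $\mathbb R^4$. In the coordinates $z=e^{s+2\pi i\theta}$ the linear action of $SL_2(\mathbb R)$ on $\mathbb C$ is $(s,\theta)\mapsto(s+\rho(g,\theta),g\theta)$, for a cocycle $\rho$. Replace translation by $\rho$ with the time $\rho$ flow of $\chi(s+2)\partial_s$. This gives a smooth action which is linear near $0$ and preserves $|z|$ where $|z|\ge1$. Rotations act as before.

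Let $\omega$ be a compactly supported smooth function on $\mathbb R^2$, equal to $1$ near $\Delta^2$. For a small rational $\lambda>0$ the map
$$\psi(y,z)=\lambda\,\omega(y)\,\chi(\log|z|)\,\big(\phi_0(y),\phi_1(y),\phi_2(y)\big)$$
takes $\mathbb R^2\times\mathbb C$ into $\Omega$. It has compact support and is invariant under the new action on $z$. So $h\in H$ acts on $\mathbb R^4$ in two ways, by
$$(y,z)\mapsto\big(y,h(\psi(y,z))z\big)\qquad\text{and}\qquad(y,z)\mapsto(y,h(0)z).$$
The two actions agree outside a compact set.

The topological group $H$ is contractible. A trivialization of the principal bundle over $BH$ therefore turns the two flat bundles into framed structures on $BH\times\mathbb R^4$, which agree outside a ball. Gluing two copies of a larger ball gives
$$\Psi:BH\times S^4\to F_4 .$$

Pull $\Psi$ back by the multiplication $B\mathbb Z\times BH\to BH$. Since $\zeta$ acts trivially, only the trivialization changes, and it changes by the loop of rotations of $\mathbb C$. So the resulting map factors through $SO(4)\times BH\times S^4$, where $SO(4)$ rotates the ball and the framing. As $H_1(SO(4))=\mathbb Z/2$, equation (3.1) gives
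$$2N\,\Psi_*(u\times[S^4])=0 . \tag{3.2}$$

We claim that $\Psi_*(u\times[S^4])$ is, up to sign, the image of $\lambda^3\in\mathbb Q=H_7(\bar P_3)$. Let $\mathcal G\subset\Gamma_4$ consist of the germs of the maps $(y,z)\mapsto(y,e^{2\pi if(y,|z|)}z)$, with $f$ independent of $|z|$ near $z=0$. Let $S$ be the circle bundle of the $z$-tangent bundle over $B\mathcal G$, and $S'$ its part over $z\ne0$. Both cycles map to $F_4$ through $S$.

The map $H_7(S')\to H_7(F_4)$ is zero. Indeed, over $z\ne0$ the groupoid is equivalent to the groupoid $\mathcal G'$ of germs $(y,s,\theta)\mapsto(y,s,\theta+f(y,s))$, and $S'\simeq B\mathcal G'\times S^1$. Choose a complete vector field on $\mathbb R$ that is zero on $(-\infty,0]$ and positive on $(0,\infty)$, and let $f$ act by its time $f$ flow. Restriction to either open half-line is a homotopy equivalence of classifying spaces. On the positive half-line we get $\mathcal G'$, and on the negative one the action is trivial. So $B\mathcal G'\to F_4$ is null-homotopic, and $S'\to F_4$ factors through $S^1$ up to homotopy.

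It therefore suffices to compare the two cycles in $H_7(S,S')$. Near $z=0$ both have holonomy given by rotations that depend only on $y$, and the frame trivializes the normal disk. So each relative class is the product of this disk with a $5$-cycle in the locus $z=0$ of $S$. That locus is the classifying space of the sheaf of real functions of $y$, regarded as an étale groupoid.

For $\lambda^3$ the $5$-cycle is $\Delta^2$ times the torus spanned by the three functions $\lambda\phi_i$. For the other class it is $S^2$ times the torus spanned by the $\lambda\omega\phi_i$, extended by zero to the second hemisphere. Near every point outside the interior of $\Delta^2$ one of these functions vanishes. That part of the chain is therefore degenerate, and the claim follows.

By (3.2), the homomorphism $H_7(\bar P_3)\to H_7(F_4)$ kills $2N\lambda^3$ for all small rational $\lambda>0$. These numbers generate $\mathbb Q$, so the homomorphism is zero. Since $F_4$ is $5$-connected, the kernel of its Hurewicz map in degree $7$ is killed by $2$. Hence $\mathbb Q=\pi_7(\bar P_3)$ maps to zero in $\pi_7(F_4)$. ∎

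**Proposition.** *Put $c_1=2$, $c_2=4$, and $c_j=2j+1$ for $j\ge3$. Let $C\subset P_\infty$ be a finite subcomplex. For $j\ge1$ there are structures on $L\oplus\mathbb R^{c_j-2}$ over $P_1\cup(C\cap P_{2j})$. The first extends the structure of $P_1$, and each of the others extends the stabilization of the preceding one.*

*Proof.* Let $k=1$ or $3$, and put $d=2k+2$. By the Hurewicz theorem $\pi_d(P_{k+1},P_k)=\mathbb Q$, and the generator $\gamma$ of $\pi_1$ acts trivially on this group.

Let $X_l$ be $P_k$ with one $d$-cell, mapped to $P_{k+1}$ by the class $1/(2^l\,l!)$. Map the cell of $X_l$ to $(l+1)(1+\gamma)$ times the cell of $X_{l+1}$. Comparing the homology of universal covers, we see that the telescope of the $X_l$ is equivalent to $P_{k+1}$ relative to $P_k$. Thus the inclusion of $P_k\cup(C\cap P_{k+1})$ factors through some $X_l$, up to homotopy relative to $P_k$.

The obstruction to extending the rank $k+1$ structure of $P_k$ over $X_l$ lies in the image of $\pi_{d-1}(\bar P_k)\to\pi_{d-1}(F_{k+1})$. It vanishes by (2) if $k=1$, and by Lemma 5 if $k=3$. This gives the structures for $j=1,2$. For $j\ge3$ we take those of Lemma 3.

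By (2), $\pi_4(F_4)=\pi_8(F_7)=0$. So after stabilization to rank $4$, respectively $7$, the two extensions are homotopic relative to $P_k$ to the structures of Lemma 3. All our structures are therefore compatible up to homotopy relative to $P_1$. The homotopy extension property makes them compatible. ∎

## 4. The converse theorem

We assemble the structures of the Proposition by letting several plane bundles share the coordinates of $\mathbb R^q$.

Fix a base point $*\in P_1$ and a frame of $L$ there. For $x\in P_\infty$ put $c(x)=c_j$, where $j\ge1$ is least with $x\in P_{2j}$. A *configuration* is a finite set of pairs $(x,w)$. Here $x\ne*$, and $w$ is an ordered $c(x)$-tuple of vectors $\pm e_i\in\mathbb R^q$. All the vectors that occur in a configuration must be pairwise orthogonal.

We topologize the configurations as a quotient of a disjoint union of products of the $P_{2j}$. When $x$ moves into a smaller $P_{2j}$, the end of $w$ is forgotten. When $x$ reaches $*$, the pair is forgotten. The group $W_q$ of signed permutations acts on this space, and we denote the homotopy quotient by $Y^+$. It carries a bundle of rank $q$, obtained from $\mathbb R^q$ by replacing the span of the first two vectors of each $w$ with $L_x$.

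Define $B'$ in the same way with $c(x)=2$ for all $x$. Let $A\subset B'$ be the part where all the points $x$ lie in $P_1$. We have maps
$$A\subset Y^+\to B'\to BO(q).$$
The sum of the structures of $P_1$ is $W_q$-invariant, so it gives a structure over $A$.

Let $N$ be the normalizer of $T$ in $O(q)$. The tuples $(e_1,e_2),(e_3,e_4),\dots$ define a map
$$BN=P_\infty^m/\!/(\Sigma_m\times W_{q-2m})\to B' .$$
It gives a map of pairs $(BT,BT_0)\to(B',A)$ which respects the structures.

**Lemma 6.** *The pairs $(Y^+,A)$ and $(B',A)$ are rational. The structure of $A$ extends over $A\cup C$ for every finite subcomplex $C\subset Y^+$. Moreover $H_i(B',Y^+;\mathbb Q)=0$ for $i\le4J+3$.*

*Proof.* Filter both configuration spaces by $\sum c(x)$. The filtration quotients are sums of products of pairs. For $Y^+$ these pairs are $(P_2,*)$ and $(P_{2j},P_{2j-2})$, and for $B'$ they are $(P_\infty,*)$. The inclusions $P_1\subset P_k$ are mod $p$ equivalences with all local coefficients, which proves the first assertion.

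For the second assertion, place the structures of the Proposition in the coordinates $w$ and take their sum. Their compatibility under stabilization says exactly that this respects the identifications. The result is $W_q$-invariant.

The same filtration shows that $H_*(Y^+;\mathbb Q)$ has as a basis the commutative monomials $b_{j_1}\cdots b_{j_r}$ with $\sum c_{j_\alpha}\le q$. For $B'$ the condition is $2r\le q$, and the map is the inclusion. For a monomial of degree at most $4J$,
$$\sum c_{j_\alpha}=2\sum j_\alpha+\#\{\alpha:j_\alpha\ge3\}\le2J+\lfloor J/3\rfloor\le q .$$
This proves the last assertion. ∎

The space $Y^+$ accounts for the Pontryagin classes. When $q=2m$ we need a second space for the multiples of the Euler class.

Put $r=\lfloor m/2\rfloor$, $a=q-2r$ and $U=\mathbb Q^a$. Choose a closed oriented surface $\Sigma$ and a representation $\pi_1\Sigma\to SL_2(\mathbb Q)$ with nonzero Euler class. One exists because $SL_2(\mathbb Q)$ contains cocompact Fuchsian groups [Ta]. Let $\Pi=(\pi_1\Sigma)^{a/2}$ act on $U$ by blocks, and let $D$ be the space of affine functions on $\mathbb R^a$ with rational coefficients.

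The group $U\rtimes\Pi$ acts on $\mathbb R^a$ and on $D$. It therefore acts on the $r$-fold fiber product of $P(D)$ over $\mathbb R^a$. Let $Y^-$ be the homotopy quotient. Like $P(D)$, it is a homotopy colimit of actions on $q$-manifolds along equivariant local diffeomorphisms. So it has a structure on
$$L_1\oplus\cdots\oplus L_r\oplus U_{\mathbb R},$$
where $U_{\mathbb R}$ is a sum of flat plane bundles.

Taking $y=0$ and the constants $\mathbb Q\subset D$ gives a subspace $Y_0^-=P_1^r\times\Sigma^{a/2}$. Both spaces map to $BO(2)^r\times\Sigma^{a/2}$ with mod $p$ acyclic fibers, so $(Y^-,Y_0^-)$ is rational.

The flat bundle over $\Sigma$ is induced by a map to $P_1$, because $\bar P_1$ is $2$-connected. By (2) the induced structure is homotopic to the flat one. We thus obtain maps of pairs
$$(Y^-,Y^-_0)\to(P_\infty^m,P_1^m)\to(B',A)$$
which respect the structures up to homotopy.

**Lemma 7.** *Let $q$ be even. Let $\mathcal M$ be a connective rational spectrum with an action of $O(q)$ and with $\pi_*\mathcal M$ finite dimensional. Suppose that reflections act on $\pi_*\mathcal M$ by $-1$. Then $H_i(Y^-;\mathcal M)\to H_i(BO(q);\mathcal M)$ is onto for $i\le2q+1$.*

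*Proof.* Let $\mathcal M'$ be $\mathcal M$ twisted by the orientation character. Since $q-1$ is odd, $H_*(BO(q-1);\mathcal M)=0$. By the Gysin sequence, cap product with the Euler class identifies $H_i(BO(q);\mathcal M)$ with $H_{i-q}(BO(q);\mathcal M')$.

Consider the part of $Y^-$ where some factor $P(D)$ lies in its end $BG_2$. It has no $\mathcal M$-homology, since $G_2$ acts by $-1$. Relative to this part, $Y^-$ is the disk bundle of $\bigoplus L_i$ over the locus where all factors lie in $BG_0$. That locus is finitely covered by
$$K=B\big((D/\mathbb Z)^r\rtimes(U\rtimes\Pi)\big).$$
Let $e'$ be the Euler class of $U_{\mathbb R}$, a nonzero top class of $B\Pi=\Sigma^{a/2}$. By the Thom isomorphism it suffices to prove that
$$H_{l+a}(K;\mathcal M')\xrightarrow{\ e'\cap\ }H_l(K;\mathcal M')\to H_l(BO(q);\mathcal M') \tag{4.1}$$
is onto for $l\le q+1$.

Let $R_0=H^*(BO(q);\mathbb Q)=\mathbb Q[p_1,\dots,p_m]$. We shall construct a morphism of degree $-a$,
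$$\sigma:A_{PL}(K)\to R_0/R_0^{>q+1},\qquad\sigma(e')=1,$$
in the derived category of $R_0$-modules.

This is enough, for the following reason. The fundamental group acts trivially on $\pi_*\mathcal M'$, so the dual of $\mathcal M'$ is a finite iterated extension of constant systems. Its cochains on any $X\to BO(q)$ are therefore $A_{PL}(X)\otimes_{R_0}V$, where $V$ is a finite semifree $R_0$-module in nonnegative degrees. The dual of (4.1), followed by $\sigma\otimes1$, is the projection $V\to V/R_0^{>q+1}V$. This is injective on cohomology in degrees at most $q+1$.

To construct $\sigma$, divide the fundamental group of $K$ by its central subgroup $(\mathbb Q/\mathbb Z)^r$. The quotient is $(U\oplus(U^*)^r)\rtimes\Pi$. So $A_{PL}(K)$ is equivalent to the algebra of forms on $B\Pi$ with values in the local system
$$\Lambda=\textstyle\bigwedge(U^*\oplus U^r).$$
The Euler class $t_i$ of $L_i$ is the class of a Heisenberg extension. Up to sign it is the canonical element of $U^*\otimes U\subset\Lambda$, formed with the $i$-th copy of $U$. The $p_j$ act through the elementary symmetric functions of the $t_i^2$.

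By Cauchy's formula, the $GL(U)$-invariants of $\bigwedge^kU^*\otimes\bigwedge^k(U^r)$ are $\operatorname{Sym}^k\mathbb Q^r$ for $k\le a$. Hence
$$\Lambda^{GL(U)}=\mathbb Q[t_1,\dots,t_r]/(\text{degree}>2a),\qquad\deg t_i=2 .$$
Project $\Lambda$ onto these invariants, integrate over $B\Pi$, and average over signed permutations of the $t_i$. Each of these operations is an $R_0$-linear chain map.

We have $2a\ge q$ and $4(r+1)>q+1$. So the quotient of the target by its part of degree greater than $q+1$ is $R_0/R_0^{>q+1}$. A scalar multiple of the composite is the required $\sigma$. ∎

**Theorem.** *Let $\nu$ be an oriented vector bundle of rank $q\ge2$ over a finite complex $X$ of any dimension. If $\nu$ has height at most $n(q)$, then it is the normal bundle of a smooth Haefliger structure.*

*Proof.* For $q=2$ the hypothesis says that the cube of the rational Euler class is zero. Then $X$ maps to the double cover of $P_2$, which is the homotopy fiber of $x^3:BSO(2)\to K(\mathbb Q,6)$. The Proposition with $j=1$ gives the structure.

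Let $q\ge3$ and put $n=n(q)$, an odd number. Let $Y$ be the pullback to $BSO(q)$ of the Sullivan realization of $R\to R/R^{>n}$. By hypothesis the classifying map of $\nu$ lifts to $Y$.

There is a fibration $Z\to Y\to Y_{\mathbb Q}$ of simply connected spaces, with $Z$ as in Lemma 2. The fiber is rationally acyclic and the base is mod $p$ acyclic for all $p$. So $H_*(Y,Z;\mathbb Z)=\widetilde H_*(Y_{\mathbb Q};\mathbb Q)$, which is concentrated in even degrees less than $n$. Hence $Y$ is obtained from $Z$, up to homotopy, by attaching cells of dimension at most $n$.

The image of $X$ meets only finitely many of these cells. By Lemma 1 it suffices to prove that $\partial$ vanishes on $H_n(BSO(q),Z;\mathcal M)$ for every admissible $\mathcal M$.

The pairs $(BSO(q),Z)$ and $(BT,BT_0)$ are rational. The $\mathcal M_{\mathbb Q}$-homology of $Z$ and of $BT_0$ is $\pi_*\mathcal M_{\mathbb Q}$, which vanishes in degrees $n-1$ and $n$. So the map
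$$H_n(BT,BT_0;\mathcal M)\to H_n(BSO(q),Z;\mathcal M)$$
is identified with $H_n(BT;\mathcal M_{\mathbb Q})\to H_n(BSO(q);\mathcal M_{\mathbb Q})$. It is onto by the transfer, and it commutes with $\partial$ by Lemma 2. It remains to show that $\partial z=0$ for every $z\in H_n(BT;\mathcal M_{\mathbb Q})$. We may compute $\partial z$ in the pair $(B',A)$.

The cohomology of $BO(q)$ with orientation-twisted rational coefficients vanishes below degree $q$. The homotopy of $\mathcal M_{\mathbb Q}$ lies in degrees $0,\dots,q-2$. So no $k$-invariant connects the two eigenspaces of a reflection, and
$$\mathcal M_{\mathbb Q}=\mathcal M^+\vee\mathcal M^-,$$
where reflections act on $\pi_*\mathcal M^\pm$ by $\pm1$. Write $z=z^++z^-$ accordingly.

Since $n\le4J+3$, Lemma 6 gives $H_n(B',Y^+;\mathcal M^+)=0$. So the image of $z^+$ in $H_n(B';\mathcal M^+)$ comes from $Y^+$.

Since $O(q)/N$ is rationally acyclic, $H_n(BN;\mathcal M^-)=H_n(BO(q);\mathcal M^-)$. If $q$ is odd, this group is zero. If $q$ is even, the image of $z^-$ in it comes from $Y^-$, by Lemma 7.

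The pairs $(Y^+,A)$, $(Y^-,Y_0^-)$ and $(B',A)$ are rational. So, with the original coefficients $\mathcal M$, the image of $z$ in $H_n(B',A;\mathcal M)$ is a sum of classes coming from $H_n(Y^+,A;\mathcal M)$ and $H_n(Y^-,Y_0^-;\mathcal M)$. On the first group $\partial$ vanishes by Lemma 6. On the second it vanishes because the structure is defined over all of $Y^-$. Therefore $\partial z=0$. ∎

**Corollary 1.** *Let $\xi$ be a plane field of codimension $q\ge2$ on a closed manifold $M$, with oriented normal bundle $\nu$.*

1. *If $\nu$ has height at most $n(q)$, then $\xi$ is homotopic to a smooth foliation. This holds in particular if the rational Pontryagin and Euler classes of $\nu$ vanish.*
2. *If $q=3$, then $\xi$ is homotopic to a smooth foliation if and only if $p_1(\nu)^2=0$ in $H^8(M;\mathbb Q)$.*
3. *If $q\in\{5,7,9,11\}$ and $M$ is formal, then $\xi$ is homotopic to a smooth foliation if and only if the rational Pontryagin ring of $\nu$ vanishes above degree $2q$.*

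*Proof.* Sufficiency follows from the Theorem, property (1), and the remarks after the definition of height. Necessity is Bott's theorem. ∎

**Corollary 2.** *Consider a smooth bundle over a closed oriented manifold of any dimension, with closed fiber of dimension $q\ge2$ and oriented vertical tangent bundle. If the vertical tangent bundle has height at most $n(q)$, then the bundle is cobordant to a flat bundle. For $q=3$ it is enough that its rational Pontryagin class have square zero.*

*Proof.* Combine the Theorem with property (3). ∎

We have not settled the Converse Problem for $q=6,8,10$ or for $q\ge12$. For even $q$ the height condition is only claimed to be sufficient, since Bott's theorem allows multiples of the Euler class up to degree $3q$.

## References

[BG] J. C. Becker and D. H. Gottlieb, *The transfer map and fiber bundles*, Topology 14 (1975), 1–12.

[B] R. Bott, *On a topological obstruction to integrability*, Proc. Sympos. Pure Math. 16 (1970), 127–131.

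[BH] R. Bott and J. Heitsch, *A remark on the integral cohomology of $B\Gamma_q$*, Topology 11 (1972), 141–146.

[BK] A. K. Bousfield and D. M. Kan, *Homotopy limits, completions and localizations*, Lecture Notes in Math. 304, Springer, 1972.

[DDK] E. Dror, W. G. Dwyer and D. M. Kan, *An arithmetic square for virtually nilpotent spaces*, Illinois J. Math. 21 (1977), 242–254.

[H] A. Haefliger, *Homotopy and integrability*, Lecture Notes in Math. 197 (1971), 133–163.

[JMO] S. Jackowski, J. McClure and B. Oliver, *Homotopy classification of self-maps of BG via G-actions, I*, Ann. of Math. 135 (1992), 183–226.

[KW] J. R. Klein and E. B. Williams, *Homotopical intersection theory I*, Geom. Topol. 11 (2007), 939–977.

[Me1] G. Meigniez, *Quasicomplementary foliations and the Mather–Thurston theorem*, Geom. Topol. 25 (2021), 643–710.

[Me2] G. Meigniez, *On the Haefliger–Thurston conjecture*, arXiv:2103.13897.

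[Mi] J. Milnor, *On the homology of Lie groups made discrete*, Comment. Math. Helv. 58 (1983), 72–85.

[Mo] S. Morita, *Nontriviality of the Gelfand–Fuchs characteristic classes of flat $S^1$-bundles*, Osaka J. Math. 21 (1984), 545–563.

[Na1] S. Nariman, *Stable homology of surface diffeomorphism groups made discrete*, Geom. Topol. 21 (2017), 3047–3092.

[Na2] S. Nariman, *On flat manifold bundles and the connectivity of Haefliger's classifying spaces*, arXiv:2202.00052.

[N] V. Nistor, *The index of operators on foliated bundles*, J. Funct. Anal. 141 (1996), 421–434.

[PS] W. Parry and C.-H. Sah, *Third homology of $SL(2,\mathbb R)$ made discrete*, J. Pure Appl. Algebra 30 (1983), 181–209.

[Sh] H. Shulman, *Secondary obstructions to foliations*, Topology 13 (1974), 177–183.

[Su] D. Sullivan, *Infinitesimal computations in topology*, Publ. Math. IHES 47 (1977), 269–331.

[Ta] K. Takeuchi, *Fuchsian groups contained in $SL_2(\mathbb Q)$*, J. Math. Soc. Japan 23 (1971), 82–94.

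[T1] W. Thurston, *The theory of foliations of codimension greater than one*, Comment. Math. Helv. 49 (1974), 214–231.

[T2] W. Thurston, *Foliations and groups of diffeomorphisms*, Bull. Amer. Math. Soc. 80 (1974), 304–307.

[Ts] T. Tsuboi, *On the foliated products of class $C^1$*, Ann. of Math. 130 (1989), 227–271.
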